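# The monodromy of toric exponential sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Laurent polynomials with a fixed set of exponents that generates the lattice and surrounds the origin. We prove that, unless the variables separate, the monodromy group of the associated exponential sums is special linear, symplectic or orthogonal, up to scalars and finite index. This holds in every sufficiently large characteristic, and also for the differential Galois group of the corresponding GKZ system. No lower bound on the number of monomials is needed.

## 1. Results

Let $A\subset\mathbb Z^d\setminus\{0\}$ be a finite set that generates $\mathbb Z^d$ and whose convex hull $\Delta$ contains $0$ in its interior. Put $m=d!\operatorname{vol}\Delta$, $T=\mathbb G_m^d$, and
$$f_c(x)=\sum_{a\in A}c_ax^a,\qquad S(c)=\sum_{x\in T(\mathbb F_q)}\psi\bigl(\operatorname{Tr}_{\mathbb F_q/\mathbb F_p}f_c(x)\bigr),$$
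where $\psi$ is a nontrivial additive character of $\mathbb F_p$.

For large $p$ and generic $c$, the number $(-1)^dS(c)$ is the trace of Frobenius on a lisse $\ell$-adic sheaf $\mathcal F_A$ of rank $m$, pure of weight $d$ (Adolphson–Sperber [AS], Denef–Loeser [DL]). The distribution of the sums is governed by the monodromy group of $\mathcal F_A$. The complex analogue of $\mathcal F_A$ is the connection $M_A$ satisfied by the integrals $\int e^{f_c}\,dx/x$. It is the confluent GKZ system with parameter $0$.

Call $A$ *decomposable* if $A=A_1\sqcup A_2$ with both parts nonempty and $\mathbb Z^d=\mathbb ZA_1\oplus\mathbb ZA_2$. Then $\mathcal F_A$ and $M_A$ are external tensor products, so it suffices to treat indecomposable sets. Call $A$ *odd* if some $\tau\in\{\pm1\}^d$ satisfies $\tau^a=-1$ for all $a\in A$. Put
$$G_A=\begin{cases}\mathrm{SL}_m&\text{if $A$ is not odd,}\\ \mathrm{Sp}_m&\text{if $A$ is odd and $d$ is odd,}\\ \mathrm{SO}_m&\text{if $A$ is odd and $d$ is even.}\end{cases}$$

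**Theorem A.** *If $A$ is indecomposable, the differential Galois group $G$ of $M_A$ satisfies $[G^0,G^0]=G_A$.*

**Theorem B.** *If $A$ is indecomposable and $p>p_0(A,\ell)$, the same holds for the geometric monodromy group of $\mathcal F_A$.*

**Corollary (Sato–Tate law).** *For such $A$ and $p$, let $c$ be uniform in $\mathbb F_q^A$ and let $q\to\infty$ through powers of $p$.*

- *If $A$ is not odd, $q^{-d/2}|S(c)|$ converges in law to $|\operatorname{tr}g|$, for Haar-random $g\in\mathrm{SU}(m)$.*
- *If $A$ is odd and $d$ is odd, $q^{-d/2}S(c)$ converges in law to the trace on $\mathrm{USp}(m)$.*
- *If $A$ is odd and $d$ is even, it converges along even powers of $p$ to the trace on $\mathrm{SO}(m)$ or $\mathrm O(m)$.*

By Givental's mirror theorem [Gi], Theorem A also applies to the quantum connection of every smooth toric Fano variety that is not a product. There "odd" means that the Fano index is even.

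**Previous results.** Katz treated the case $|A|=d+1$, which is that of Kloosterman sheaves [K1, K2]. His $G_2$ in characteristic $2$ shows that small primes must be excluded. Large monodromy was also known in two further situations:

- when the critical values form a Sidon set, a condition verified mainly in one variable [K2, Ch. 7], [KS];
- when the family has enough functions for the fourth moment to be computed by counting [K3], [FFK].

If $|A|<2d$, the variety $\{x_1^a+x_2^a=x_3^a+x_4^a\text{ for all }a\in A\}$ has dimension greater than $2d$, so counting its components does not give the fourth moment. Ebadi [E1, E2] treated one family with few monomials by a special computation on the Cayley cubic. For general $A$, the rank and irreducibility are understood [Ad, Fu, RL, SW]. To my knowledge the group was not.

Theorems A and B are new in covering every $A$ as above. They do not treat multiplicative twists, and $p_0$ is not explicit. In Ebadi's family the origin is a vertex of the Newton polytope, so the theorems do not apply to it. A separate short argument (§9) answers a question left open in [E3].

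**Theorem C.** *For even $n$ and $p\ge5$, the sheaf $\mathcal W_n$ of [E3] has full symplectic geometric monodromy on the locus $h=(h_1,-h_1,\dots,h_{n/2},-h_{n/2})$.*

**Method.** As in [E3], we read the critical values in the local monodromy at the end of a ray. Their Galois transitivity makes the representation minuscule, an idea used for abelian varieties by Krämer [Kr]. We exclude nonstandard minuscule representations using a few coefficients of the expansions of the critical values (§§3–5). We exclude tensor products using the plurisubharmonic variation of Pólya's indicator diagram of the compact period (§6). The passage to characteristic $p$ follows the idea of [K2, Ch. 14].

From now on $A$ is indecomposable. In §§2–7 we work over $\mathbb C$.

## 2. Critical values as weights

A *relation* is a vector $u\in\mathbb R^A$ with $\sum u_aa=0$. For $F\subset A$ write $u(F)=\sum_{a\in F}u_a$.

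A point $x$ is critical for $f_c$ exactly when $\sum c_ax^aa=0$. So the critical pairs $(x,c)$ form a vector bundle over $T$, which is irreducible. Along a branch $x_j(c)$ of critical points, the critical value $v_j$ satisfies
$$\partial v_j/\partial c_a=x_j^a.\tag{1}$$
Hence distinct branches have distinct values.

Let $U\subset(\mathbb C^\times)^A$ be the set where $f_c$ is nondegenerate for $\Delta$ and has $m$ distinct critical values. It is Zariski open, and it is dense by Kouchnirenko's theorem and (1). Let $\tilde U\to U$ be a connected component of the cover that numbers the critical points. Its deck group $\Gamma$ permutes $v_1,\dots,v_m$ transitively.

**Lemma 1.** *No three of the functions $v_j$ lie on a real affine line. For almost every $c$, no three of the numbers $v_j(c)$ are collinear.*

*Proof.* For a $\Gamma$-invariant inner product on their real span, the $v_j$ lie on a sphere. This gives the first claim. The second follows because a holomorphic function $(v_1-v_2)/(v_1-v_3)$ that is real on a set of positive measure is a real constant. ∎

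We use the following standard facts about $M=M_A$.

- $M$ is the Fourier–Laplace transform of $\iota_+\mathcal O_T$, where $\iota(x)=(x^a)_{a\in A}$ is a closed immersion. So $M$ is irreducible and $M^\vee\cong[-1]^*M$. On $U$ it has rank $m$, with solution space $V=H_d(T,f_c^{-1}(-R);\mathbb C)$ for $R\gg0$ [Ad, ET].
- On the ray $t\mapsto tc$, the connection is regular at $t=0$. For generic $|\theta|<\pi/2$, the thimbles $\gamma_j$ over the half-lines $v_j-e^{i\theta}\mathbb R_{\ge0}$ form a basis of $V$. Their integrals are the Borel sums of the formal solutions at infinity, and are asymptotic to nonzero multiples of $t^{-d/2}e^{tv_j}$ as $t\to+\infty$ [Ph].
- The exponential torus in this basis and the Stokes matrices, which compare different $\theta$, lie in $G^0$ (Ramis; see [PS, Ch. 8]).

Let $\mathfrak g=\operatorname{Lie}G+\mathbb C\cdot1$, a reductive algebra with simple ideals $\mathfrak g_i$. By the last fact, it contains $\operatorname{diag}(v_j(c))$, which has distinct eigenvalues. So the diagonal elements of $\mathfrak g$ form a Cartan subalgebra $\mathfrak t$, and $V$ has $m$ distinct weights.

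As subspaces of $\mathbb C^m$, the algebra $\mathfrak t$ and its summands $\mathfrak t\cap\mathfrak g_i$ depend neither on $\theta$ nor on $c\in\tilde U$. The summands are permuted by $\Gamma$. Let $\Omega\subset\mathfrak t^*$ be the set of weights, and index the critical values by it. Thus **every linear relation among the weights $\omega\in\Omega$ holds among the functions $v_\omega$.**

Let $I\in V$ be the class of the compact torus. Its integral $I(c)$, normalized by Haar measure, is entire and satisfies $|I(c)|\le e^{\|c\|}$, where $\|c\|=\sum|c_a|$. Let $N\in\operatorname{Lie}G$ be the logarithm of the unipotent part of the monodromy around $t=0$.

**Proposition 2.** *The image of $N^d$ is $\mathbb CI$, and $N^{d+1}=0$. Moreover $V=\bigotimes V_i$ with $V_i$ a minuscule representation of $\mathfrak g_i$, and $I$ is a pure tensor.*

*Proof.* The sequence $H_d(T)\to V\to H_{d-1}(f_c^{-1}(-R))$ is exact. The monodromy is trivial on the first term. On the last term it is quasi-unipotent with $N^d=0$, by the monodromy theorem (see [DS, §2.7]). Hence $N^dV\subset\mathbb CI$.

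For negative real $c$, the solution $\int_{\mathbb R_{>0}^d}e^{tf_c}dx/x$ has order of magnitude $|\log t|^d$ as $t\to0^+$. So $N^d\ne0$.

The irreducible $G^0$-summands of $V$ are pairwise nonisomorphic. The monodromy group surjects onto $G/G^0$, so it permutes them transitively. Since $N^d$ has rank one, $I$ lies in one summand. Since $I$ is monodromy invariant, there is only one summand.

By Lemma 1, no root string contains three weights, so each $V_i$ is minuscule. Finally, write $N=\sum N_i$ with $N_i\in\mathfrak g_i$. Then $N^d$ is a multiple of the tensor product of the highest nonzero powers of the $N_i$. So its image is spanned by a pure tensor. ∎

## 3. Circuits

A subset of $A$ is *positive* if it is the support of a nonzero relation $u\ge0$. A *circuit* is a minimal positive set. A positive set is *connected* if it has no partition into two nonempty parts such that each of its circuits lies in one part.

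The set $A$ is positive, so the relations of its circuits span all relations. As $A$ is indecomposable, it is connected.

### Expansions

Let $w\in\mathbb Z_{\ge0}^A$ and $c(r)=(r^{w_a}c_a)$. Totally order the group $\mathbb Q^A$ so that $w\cdot e<w\cdot e'$ implies $e<e'$. The series $\sum\lambda_ec^e$ with well-ordered support form an algebraically closed field containing $\mathbb C(c)$. Embed the function field of $\tilde U$ in it. Any two embeddings differ by an element of $\Gamma$.

Write $\operatorname{val}$ for the least exponent of a series, and $\sim$ for equality of leading terms. Collecting terms according to $w\cdot e$ gives the Puiseux expansion along $c(r)$, whose coefficients are algebraic functions of $c$. Accordingly, $O(r^n)$ denotes a series all of whose exponents satisfy $w\cdot e\ge n$.

Taking the coefficient of a fixed monomial in each $v_\omega$ defines an element of $\mathfrak t$. Also, a character $\chi$ of $\mathbb Q^A/\mathbb Z^A$ acts by $c^e\mapsto\chi(e)c^e$ and permutes the $v_\omega$.

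For a critical point $x$ with value $v$, put $y_a=c_ax^a$. By (1), the coefficient of $c^e$ in $y_a$ is $e_a$ times its coefficient in $v$. Since $\sum y_aa=0$ and $\sum y_a=v$, every exponent $e$ of $v$ is a relation with $e(A)=1$. Moreover
$$\prod_ay_a^{u_a}=c^u,\qquad\sum_au_a\operatorname{val}y_a=u,\tag{2}$$
the first for integral relations $u$ and the second for rational ones.

**Lemma 3.** *Let $F\subsetneq A$, and suppose that $\operatorname{val}y_a$ is supported on $F$ for every $a\in F$. Then the least exponent $e$ of $v$ that is not supported on $F$ satisfies*
$$e(A\setminus F)=1,\qquad\sum_{a\in F}e_a\operatorname{val}y_a=0.$$

*Proof.* If $a\notin F$ and $e_a\ne0$, then $\operatorname{val}y_a=e$. So (2) gives
$$e(A\setminus F)\,e+\sum_{a\in F}e_a\operatorname{val}y_a=e.$$
Compare the coordinates outside $F$. ∎

Call $X\in\mathfrak t$ *circular* if its values on $\Omega$ have modulus $0$ or $1$, and no weight with $X=0$ is a linear combination of weights with $X\ne0$.

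Let $Z$ be a circuit and $\alpha$ its relation, normalized by $\alpha(Z)=1$. Let $k\ge2$ be the least positive integer for which $k\alpha$ is integral. Put
$$\sigma=\prod_{a\in Z}(c_a/\alpha_a)^{\alpha_a},$$
and let $H(\omega)$ be the coefficient of $\sigma$ in $v_\omega$.

**Lemma 4.** *Suppose $w$ vanishes exactly on $Z$. Then $H$ is circular. Its nonzero values are exactly the $k$-th roots of unity, each taken equally often. If $H(\omega)=\zeta\ne0$, then $y_a\sim\alpha_a\zeta\sigma$ for all $a\in Z$.*

*Proof.* By (2), $\alpha$ is a weighted average of the $\operatorname{val}y_a$, $a\in Z$.

If $H(\omega)=\zeta\ne0$, all these valuations are at most $\alpha$, hence equal to $\alpha$. So $y_a\sim\alpha_a\zeta\sigma$, and (2) gives $\zeta^k=1$.

If $H(\omega)=0$, none of them equals $\alpha$, so one is smaller than $\alpha$. This cannot happen for a linear combination of critical values of the first kind. Thus $H$ is circular.

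For positive real $c$, the minimum of $f_{c(r)}$ on $\mathbb R_{>0}^d$ is a critical value. It tends to $\sigma$ as $r\to0$, by the AM–GM inequality. So $H\ne0$. The characters $\chi$ then give every $\zeta\in\mu_k$ equally often. ∎

**Lemma 5.** *Let $X$ be circular, and let $P,Q\subset\mathfrak t^*$ satisfy $P+Q\subset\Omega$. If $X$ is nonconstant on both $P$ and $Q$, it takes exactly two values on each. Its values on $P+Q$ are then $\pm z\pm z'$ for some $z,z'\ne0$.*

*Proof.* Take $\xi,\xi'\in P$ and $\delta,\delta'\in Q$ with $X(\xi)\ne X(\xi')$ and $X(\delta)\ne X(\delta')$. The pairs
$$\{X(\xi+\delta),\,X(\xi'+\delta')\},\qquad\{X(\xi+\delta'),\,X(\xi'+\delta)\}$$
are disjoint and have the same sum.

If no entry is $0$, this sum vanishes, since a pair of numbers of modulus one is determined by a nonzero sum. If one entry is $0$, circularity forces its partner to be $0$, and again the sum vanishes. So $X(\xi)+X(\xi')=-X(\delta)-X(\delta')$ for all such choices, which proves the lemma. ∎

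## 4. The square case

One configuration survives Lemma 5 and needs higher-order terms. We first attach a vector $w_Z$ to each circuit $Z$.

If $Z$ generates $\mathbb Z^d$, let $w_Z=\mathbf 1_{A\setminus Z}$. Otherwise, choose a set $E\subset A\setminus Z$ as follows.

- If $\mathbb QZ=\mathbb Q^d$, take $E=\{a\}$ with $a\notin\mathbb ZZ$.
- If $\mathbb QZ\ne\mathbb Q^d$, consider the relations modulo $\mathbb QZ$ among the elements of $A\setminus\mathbb QZ$. They are spanned by the nonnegative ones of minimal support. Since $A$ is indecomposable, one of these fails to hold in $\mathbb Q^d$. Let $E$ be its support. Then $|E|\ge2$.

Let $w_Z$ be $0$ on $Z$, $1$ on $E$, and $4$ elsewhere. From now on $H$ is computed with $w=w_Z$.

**Proposition 6.** *Suppose that $H(\Omega)=\mu_4$ and that one of the following holds:*

1. *$\Omega=P+Q$, with $H$ nonconstant on both $P$ and $Q$;*
2. *$V$ is a half-spin representation of $D_n$, $n\ge5$, with weights indexed by $\varepsilon\in\{\pm1\}^n$, $\prod\varepsilon_i=1$, and $H=z_1\varepsilon_1+z_2\varepsilon_2$.*

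*Then $m=4$.*

*Proof.* Let $\Phi_\zeta=H^{-1}(\zeta)\subset\Omega$.

Suppose first that $Z$ generates $\mathbb Z^d$. By Lemma 4, a critical point in $\Phi_\zeta$ tends as $r\to0$ to the critical point of $\sum_{a\in Z}c_ax^a$ given by $c_ax^a=\alpha_a\zeta\sigma$. The Hessian $\zeta\sigma\sum\alpha_aaa^{\mathsf T}$ there is invertible. So $|\Phi_\zeta|=1$ and $m=4$.

Now suppose that $Z$ does not generate $\mathbb Z^d$. We derive a contradiction.

**Step 1: a second monomial.** The relations supported on $Z\cup E$ have a basis $\alpha,\alpha'$, where $\alpha'>0$ on $E$, $\alpha'(E)=1$ and $\alpha'(Z)=0$. Write $\alpha'_a=-\alpha_a\beta_a$ for $a\in Z$, and put $\kappa_j=\sum_{a\in Z}\alpha_a\beta_a^j$. Then $\kappa_1=0$.

Let $k'$ be the order of $\alpha'$ modulo $\mathbb Z^A+\mathbb Z\alpha$, say $k'\alpha'+n_0\alpha\in\mathbb Z^A$. The choice of $E$ gives $\kappa_2>0$ and $k'\ge2$.

Let $H'(\omega)$ be the coefficient in $v_\omega$ of
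$$\sigma'=\prod_{a\in Z}(c_a/\alpha_a)^{\alpha'_a}\prod_{a\in E}(c_a/\alpha'_a)^{\alpha'_a}.$$
By Lemma 4 and (2), $\sum_{a\in E}\alpha'_a\operatorname{val}y_a=\alpha'$ for every weight. The proof of Lemma 4 therefore shows that $H'$ is circular. It also shows that if $\omega\in\Phi_\zeta$ has $H'(\omega)=\eta\ne0$, then $y_a\sim\alpha'_a\eta\sigma'$ for $a\in E$, and $\zeta^{n_0}\eta^{k'}=1$.

For positive $c$ the minimum of $f_{c(r)}$ is $\sigma+r\sigma'+o(r)$, so $H'\ne0$. Applying characters, we find that on each $\Phi_\zeta$ the nonzero values of $H'$ form a coset of $\mu_{k'}$, each taken equally often.

**Step 2: two more coefficients.** We claim that if $\omega\in\Phi_\zeta$ and $H'(\omega)=\eta\ne0$, then
$$v_\omega=\zeta\sigma+\eta\sigma'-\frac{\kappa_2}2\,\frac{(\eta\sigma')^2}{\zeta\sigma}+\frac{3\kappa_2^2-\kappa_3}6\,\frac{(\eta\sigma')^3}{(\zeta\sigma)^2}+O(r^4).\tag{3}$$

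We may assume $\zeta=\eta=1$. By Lemma 3, the least exponent $e$ not supported on $Z\cup E$, if there is one, has $e(Z)=e(E)=0$. So $w\cdot e=4$, and modulo $O(r^4)$ the series $v$ involves only $\sigma$ and $\sigma'$.

Let $\rho$ and $\lambda$ be the results of applying $\sigma\partial_\sigma$ and $\sigma'\partial_{\sigma'}$ to this part of $v$. Modulo $O(r^4)$ we have $y_a=\alpha_a(\rho-\beta_a\lambda)$ on $Z$ and $y_a=\alpha'_a\lambda$ on $E$. Taking logarithms in (2) gives
$$\log\frac\rho\sigma=O(r^2),\qquad\log\frac\lambda{\sigma'}=-\kappa_2\frac\lambda\rho-\frac{\kappa_3}2\frac{\lambda^2}{\rho^2}+O(r^3).$$
With $s=\sigma'/\sigma$, it follows that $\lambda/\sigma'=1-\kappa_2s+\frac12(3\kappa_2^2-\kappa_3)s^2+O(r^3)$. This proves (3).

**Step 3: if $k'=2$, then $3\kappa_2^2\ne\kappa_3$.** Here $\beta_a\in\frac{n_0}2+\frac1{2\alpha_a}\mathbb Z$, and $4\alpha$ is $(1,3)$, $(1,1,2)$ or $(1,1,1,1)$.

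In the first case $\beta=(3z,-z)$ with $0\ne3z\in\frac12\mathbb Z$. Then $3\kappa_2^2-\kappa_3=3z^3(9z-2)\ne0$.

In the other two cases all $\beta_a$ lie in $\frac{n_0}2+\mathbb Z$. Let $b>0$ be their maximum. Since $\kappa_1=0$ and $\alpha_a\ge\frac14$, we have $\kappa_2\ge b^2/3$. If $b=\frac12$, we also have $\kappa_2\ge\frac14$. So $3\kappa_2\ge b$ in all cases, and $\kappa_3<b\kappa_2\le3\kappa_2^2$.

**Step 4: a forbidden parallelogram.**

> $(*)$ There is no relation $\omega_1-\omega_2=\omega_3-\omega_4$ with $\omega_1,\omega_2\in\Phi_\zeta$ and $\omega_3,\omega_4\in\Phi_{\zeta'}$, where $\zeta'=\pm i\zeta$, all $\eta_j=H'(\omega_j)$ are nonzero, and $\eta_1/\eta_2$ generates $\mu_{k'}$.

Indeed, $\eta_1-\eta_2=\eta_3-\eta_4$ forces $(\eta_3,\eta_4)=(\eta_1,\eta_2)$ or $(-\eta_2,-\eta_1)$. If $k'\ge3$, then $\eta_1^2\ne\eta_2^2$, and the third term of (3) violates the relation. If $k'=2$, the fourth term does, by Step 3.

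**Step 5: case 1.** By Lemma 5, $H$ splits $P$ into $P^\pm$ and $Q$ into $Q^\pm$. The four sets $\Phi_\zeta$ are the $P^\pm+Q^\pm$, and changing one sign multiplies $\zeta$ by $\pm i$.

Suppose $H'$ is constant on one of the four parts, say $Q^+$. Take $\delta\in Q^+$ and $\delta'\in Q^-$. The set $H'(P^++\delta)$ contains a coset of $\mu_{k'}$, and its translate $H'(P^++\delta')$ lies in the closed unit disc. So $H'(\delta')=H'(\delta)$, contradicting $(*)$.

Otherwise Lemma 5 applies to $H'$ on every $\Phi_\zeta$, and leaves two possibilities. If $k'=4$ and $H'$ has no zeros, we again contradict $(*)$.

The other possibility is that $k'=2$ and $H'$ takes values $\eta,0,-\eta$. On each of $P^\pm,Q^\pm$ it then takes two values differing by $\eta$. Choose differences $\xi^\pm\in P^\pm-P^\pm$ and $\delta^\pm\in Q^\pm-Q^\pm$ on which $H'=\eta$. Each $D_{st}=\xi^s+\delta^t$ is the difference of two weights of $P^s+Q^t$ with $H'=\eta$ and $H'=-\eta$. Clearly
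$$D_{++}+D_{--}=D_{+-}+D_{-+}.$$
The fourth term of (3) gives opposite nonzero values on the two sides, a contradiction.

**Step 6: case 2.** The function $H'$ has mean zero on each $\Phi_\zeta$, so $H'=\sum_{i\ge3}z'_i\varepsilon_i$.

If $n=5$, change all signs except $\varepsilon_2$. This maps $\Phi_\zeta$ to $\Phi_{\pm i\zeta}$, negates $H'$, and negates differences within $\Phi_\zeta$. It contradicts $(*)$.

Let $n\ge6$. At most two $z'_i$ are nonzero. For if $z'_3z'_4z'_5\ne0$, we contradict Lemma 5 by varying $(\varepsilon_1,\varepsilon_3,\varepsilon_4)$ and $(\varepsilon_2,\varepsilon_5)$, each with fixed product. So we may assume $z'_{n-1}=z'_n=0$. Every value of $H'$ on $\Phi_\zeta$ is then attained with $\varepsilon_n=1$. Changing $\varepsilon_1$ and $\varepsilon_n$ contradicts $(*)$. ∎

## 5. The simple case

**Proposition 7.** *If $[\mathfrak g,\mathfrak g]$ is simple, it is $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$.*

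*Proof.* Circuits with $k=2$ have the form $\{a,-a\}$ and are pairwise disjoint. Since $A$ is connected, either $A=\{\pm1\}$ and $m=2$, or some circuit has $k\ge3$. Take such a circuit. The values of $H$ are then not collinear. We go through the other minuscule representations.

*Exterior powers $\bigwedge^j\mathbb C^n$, with $n\ge5$ and $2\le j\le n/2$.* The values of $H$ are the sums of $j$ of certain numbers $z_1,\dots,z_n$. Whenever three $z_i$ are distinct, Lemma 5 shows that the other $n-3$ are equal. So, after renumbering, $z_3=\dots=z_n$ and $z_1,z_2,z_3$ are not collinear.

The values of $H$ therefore form a parallelogram, which must be $\mu_4$. Two of the multiplicities are $\binom{n-2}{j-2}<\binom{n-2}{j-1}$. This contradicts Lemma 4.

*Spin representations of $B_n$, $n\ge3$.* The weights form a cube, and $H$ depends on at least two coordinates. Lemma 5 gives $H(\Omega)=\mu_4$. This contradicts Proposition 6(1).

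*Half-spin representations of $D_n$, $n\ge5$.* Write $H=z_0+\sum z_i\varepsilon_i$, with $z_1,z_2$ linearly independent over $\mathbb R$. For $i\ge3$, varying $(\varepsilon_1,\varepsilon_2,\varepsilon_i)$ with either fixed product gives at least three values. By Lemma 5, $z_{i'}=0$ for all $i'\ge3$ other than $i$. Hence $z_3=\dots=z_n=0$.

Lemma 5 now shows that $z_0=0$, so $H$ has no zeros. Thus $H(\Omega)=\mu_4$, contradicting Proposition 6(2).

*The representations $27$ of $E_6$ and $56$ of $E_7$.* With respect to a subsystem $D_5$, respectively $D_6$, the weights lie in parallel layers of sizes $1,16,10$, respectively $12,32,12$. The Weyl conjugates of the normal to the layers span the root space. So we can choose the subsystem with its normal outside the plane spanned by $\operatorname{Re}H$ and $\operatorname{Im}H$.

Then $H$ is not collinear on the half-spin layer. The previous argument shows that on this layer $H=z_1\varepsilon_1+z_2\varepsilon_2$, without zeros.

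On the adjacent vector layer, $H$ takes values $z$ and $z\pm2z_1$ for some $z$. All lie in the closed unit disc, so $|z|<1$ and hence $z=0$. The weights with $H\ne0$ thus include the half-spin layer and a weight outside it. They span $\mathfrak t^*$, while $H$ has a zero. This contradicts circularity. ∎

## 6. Tensor products

**Proposition 8.** *If $[\mathfrak g,\mathfrak g]$ is not simple, then $m=4$, so that it equals $\mathfrak{so}_4$.*

Throughout this section we assume that there are at least two factors and that $m\ne4$. Decompose $(v_\omega)\in\mathfrak t$ as
$$v_\omega=v^0+\sum_iv^i_{\omega_i},$$
where $v^0$ is the mean critical value and $\omega_i$ is the component of $\omega$ among the weights of $V_i$. We abbreviate plurisubharmonic to psh.

### Indicator diagrams

Expand $I$ in a thimble basis, locally on $\tilde U$. Since $I$ is a pure tensor, the weights that occur form a product set $\prod J_i$. Put
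$$h_i=\max_{\xi\in J_i}\operatorname{Re}v^i_\xi,\qquad h=\operatorname{Re}v^0+\sum_ih_i.$$
Where the $\operatorname{Re}v_\omega$ are distinct, we have $h(c)=\lim_{t\to+\infty}t^{-1}\log|I(tc)|$. So the maximizing weight, and hence each $h_i$, is independent of $\theta$. By continuity the $h_i$ are well-defined continuous psh functions on $\tilde U$, permuted by $\Gamma$.

The function $t\mapsto h_i(tc)$ on $\mathbb C^\times$ is subharmonic and positively homogeneous. Hence
$$h_i(tc)=\max_{z\in K_i(c)}\operatorname{Re}(tz)$$
for a convex polygon $K_i(c)$, possibly degenerate, with vertices among the $v^i_\xi(c)$. Likewise $h$ is the support function of $K=v^0+\sum K_i$, which lies in the disc of radius $\|c\|$.

By Lemma 1, for almost every $c$ no edges of different $K_i$ are parallel. Each edge of $K_i$ is then a translate of an edge of $K$ whose endpoints are critical values with weights differing only in the $i$-th component.

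Let $l_i(c)=\int_0^{2\pi}h_i(e^{i\theta}c)\,d\theta$ be the perimeter of $K_i(c)$. It is psh, and $l_i(tc)=|t|\,l_i(c)$. Therefore $|e^g|\,l_i$ is psh for every local holomorphic function $g$, which means that $\log l_i$ is psh.

No $l_i$ vanishes identically. Otherwise $K_i=\{v^i_{\xi_i}\}$ for a fixed $\xi_i$. The weights with $\omega_i=\xi_i$ for all such $i$ would then form a nonempty proper $\Gamma$-stable subset of $\Omega$.

### A convex set of relations

The function
$$\Theta=\max_{i\ne i'}\log(l_il_{i'})$$
descends to $U$ and is at most $2\log(2\pi\|c\|)$. So it extends to a psh function on $\mathbb C^A$, not identically $-\infty$.

The function $\bar\Theta(s)=\sup\{\Theta(c):|c_a|\le e^{s_a}\}$ is convex on $\mathbb R^A$. It is nondecreasing in each variable, and it increases by $2t$ when $t$ is added to all $s_a$. It is invariant under $s_a\mapsto s_a+\langle a,\xi\rangle$, because $\Theta$ is $T$-invariant. Consequently
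$$\lim_{t\to\infty}\bar\Theta(ts)/t=\max_{u\in\Pi}u\cdot s,$$
where $\Pi$ is a nonempty compact convex set of relations $u\ge0$ with $u(A)=2$.

**Lemma 9.** *Let $w\in\mathbb Z^A_{\ge0}$ vanish exactly on a positive set $F$, and put $\nu=\min_{u\in\Pi}w\cdot u$. There are $i\ne i'$ and weights $\omega^1,\dots,\omega^4$ with the following properties.*

- *The weights $\omega^1,\omega^2$ differ only in component $i$, and $\omega^3,\omega^4$ differ only in component $i'$.*
- *Each $v_{\omega^j}(c(r))$ has a finite limit as $r\to0$, depending only on $c_F=(c_a)_{a\in F}$.*
- *The orders in $r$ of $v_{\omega^1}-v_{\omega^2}$ and $v_{\omega^3}-v_{\omega^4}$ add up to $\nu$.*

*Proof.* We use compactness of psh functions in $L^1_{\rm loc}$ and Hartogs' lemma [Hö, Theorem 4.1.9].

The psh functions $c\mapsto\Theta(c(r))/|\log r|$ are at most $o(1)$ on compact sets. Their suprema on the unit polydisc tend to $-\nu$. Any $L^1_{\rm loc}$ limit is psh and bounded above on $\mathbb C^A$, hence constant. By Hartogs' lemma this constant is $-\nu$.

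Similarly, any $L^1_{\rm loc}$ limit of the locally bounded psh functions $h(c(r))$ is at most $\|c_F\|$. So it does not depend on the other coordinates.

Hence there is a sequence $r_n\to0$ such that, for almost every $c$,
$$\Theta(c(r_n))/\log r_n\to\nu,\qquad K(c(r_n))\to K_0(c_F),$$
where $K_0(c_F)$ is compact and convex. For the second limit we use Fubini's theorem on the circles $e^{i\theta}c$ and the equicontinuity of support functions.

The boundary of $K_0(c_F)$ has area zero. So if a branch has a finite limit that depends on some $c_a$ with $a\notin F$, that limit avoids $\partial K_0(c_F)$ for almost every $c$.

Fix $c$ outside all these null sets, and such that the critical values and their differences have their generic orders in $r$. Pass to a subsequence along which the pair $i,i'$ realizing $\Theta$ is constant, as are the labels of the edges of $K$ corresponding to the longest edges of $K_i$ and $K_{i'}$. The endpoints of these edges are bounded and tend to $\partial K_0(c_F)$. Their weights have the required properties. ∎

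Put $\phi(F)=\max_{u\in\Pi}u(F)$.

**Lemma 10.** *For every positive set $F$, either $\phi(F)=2$ or $\phi(F)\le1$. For every circuit $Z$, we have $\phi(Z)\le1$.*

*Proof.* For the four weights of Lemma 9, all $y_a$ are $O(1)$. Apply (2) to a nonnegative relation with support $F$. It shows that $y_a$ has a nonzero limit for each $a\in F$. So $\operatorname{val}y_a$ is an exponent of the limit of $v$, and is supported on $F$.

Take $F\ne A$ and $w=\mathbf 1_{A\setminus F}$. By Lemma 3, each of the four critical values equals its limit plus $O(r)$. So each of the two orders is $0$ or at least $1$. Since $\nu=2-\phi(F)$, the first claim follows.

Suppose $\phi(Z)=2$, and take $w=w_Z$. Then $\nu=0$. The four limits are nonzero and equal $H(\omega^j)\sigma$. Hence $H(\omega^1)\ne H(\omega^2)$ and $H(\omega^3)\ne H(\omega^4)$.

Write $\Omega=P+Q$, separating factor $i$ from the others. By Lemma 5, the values of $H$ are $\pm z\pm z'$. Two adjacent values are nonzero, so $z\ne\pm z'$. Thus $H(\Omega)=\mu_4$, and Proposition 6 gives $m=4$, which we excluded. ∎

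### Proof of Proposition 8

The set $A$ is connected and $\phi(A)=2$. Let $B$ be a minimal connected positive set with $\phi(B)=2$. Among the $u\in\Pi$ supported in $B$, choose one with minimal support $S$. By Lemma 10, $S$ is not a circuit.

Choose a circuit $Z\subset S$, and subtract from $u$ the largest multiple of its relation that leaves $u$ nonnegative. The result has a positive support $F\subsetneq S$, and $S=Z\cup F$.

By minimality of $S$ and Lemma 10, $u(F)\le1$ and $u(Z)\le1$. Since $u(S)=2$, we get $u(Z)=1$ and $Z\cap F=\emptyset$.

Let $B'$ be maximal among the connected positive sets with $Z\subset B'\subsetneq B$. Minimality of $B$ and Lemma 10 give $u(B')\le1$. So $B'\cap F=\emptyset$.

As $B$ is connected, some circuit $Y\subset B$ meets both $B'$ and $B\setminus B'$. By maximality $B=B'\cup Y$, so $F\subset Y$. Since $Y$ is a minimal positive set, $F=Y$. But $Y$ meets $B'$ and $F$ does not, a contradiction. ∎

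## 7. Proof of Theorem A

By Propositions 7 and 8, $[\mathfrak g,\mathfrak g]$ is $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$. It remains to decide which.

Suppose $A$ is odd. The substitution $x\mapsto\tau x$ gives $M\cong[-1]^*M\cong M^\vee$. So $G$ preserves a nondegenerate form $\langle\,,\rangle$, which is symmetric or alternating. The form $\langle\,\cdot\,,N^d\,\cdot\,\rangle$ has rank one, so it cannot be alternating. Hence $\langle\,,\rangle$ has sign $(-1)^d$, and $[G^0,G^0]=G_A$.

Conversely, suppose $[\mathfrak g,\mathfrak g]$ preserves a nondegenerate form. Then the weights are paired so that $v_\omega+v_{\omega^*}=2v^0$. The group $G$ preserves the form up to a character, so $M\cong[-1]^*M\otimes\Lambda$ with $\Lambda$ of rank one and exponent $2v^0$ along rays.

This isomorphism respects the image of $N^d$. Comparing growth rates on rays gives
$$h(c)=h(-c)+2\operatorname{Re}v^0(c),$$
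where, as in §6, $h(c)$ is the exponential growth rate of $I(tc)$ and $|h(c)|\le\|c\|$.

So the rational function $v^0$, homogeneous of degree one, is locally bounded on $\mathbb C^A$. It is therefore linear. It is also $T$-invariant, and $0\notin A$, so $v^0=0$. By (1), $x_{\omega^*}^a=-x_\omega^a$ for all $a\in A$. Thus $A$ is odd. ∎

## 8. Proof of Theorem B and the Corollary

For a reductive group acting on $V$, let $\mathsf M_n$ be the dimension of its invariants in $(V\otimes V^\vee)^{\otimes n}$. This depends only on the image of the group in $\mathrm{PGL}(V)$.

**Comparison of moments.** Define $s_n:T^{2n}\to\mathbb A^A$ by
$$s_n=\sum_{i\le n}\iota(x_i)-\sum_{i>n}\iota(x_i).$$
On a dense open set, and up to shift and twist, the Fourier transform of $Rs_{n!}\overline{\mathbb Q}_\ell$ is $(\mathcal F_A\otimes\mathcal F_A^\vee)^{\otimes n}$. The Fourier transform permutes the simple perverse sheaves and sends the skyscraper $\delta_0$ to the constant sheaf.

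So $\mathsf M_n(G_{\rm geom})$ is the multiplicity of $\delta_0$ in the class of $Rs_{n!}\overline{\mathbb Q}_\ell$ in the Grothendieck group of perverse sheaves over $\overline{\mathbb F}_p$. The same argument for $\mathcal D$-modules, with the Riemann–Hilbert correspondence, identifies $\mathsf M_n(G)$ with this multiplicity over $\mathbb C$.

For fixed $n$ and large $p$ the two multiplicities agree, by the specialization theorem for perverse sheaves [BBD, §6.1].

**One moment suffices.** If $A$ is odd, the cup product and $\tau$ give a perfect $(-1)^d$-symmetric pairing $\mathcal F_A\otimes\mathcal F_A\to\overline{\mathbb Q}_\ell(-d)$ over $\mathbb F_p$. So in every case the projective image of $G_{\rm geom}$ has a subgroup of index at most two inside the projective image of $G_A$.

Let $C$ be the compact form of the projective image of $G_A$. It is connected and semisimple. A standard consequence of Jordan's theorem is that every proper closed subgroup of $C$ is conjugate into one of finitely many proper closed subgroups $C_1,\dots,C_s$.

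For each closed subgroup $C'\subset C$, Laplace's method gives
$$\mathsf M_n(C')=\int_{C'}|\operatorname{tr}|^{2n}\asymp m^{2n}n^{-\dim C'/2}\qquad(n\to\infty).$$
Fix $n$ with $\mathsf M_n(C_i)>2\mathsf M_n(C)$ for all $i$. If the projective image of $G_{\rm geom}$ did not contain that of $G_A$, we would have
$$\mathsf M_n(G_{\rm geom})\ge\tfrac12\min_i\mathsf M_n(C_i)>\mathsf M_n(C)\ge\mathsf M_n(G).$$
This is impossible for large $p$, which proves Theorem B.

**The Corollary.** If $A$ is not odd, then $G_{\rm geom}\supset\mathrm{SL}_m$, and a constant twist of weight zero makes the arithmetic and geometric groups equal. If $A$ is odd, the pairing puts the normalized arithmetic group in $\mathrm{Sp}_m$ or $\mathrm O_m$. Deligne's equidistribution theorem [De, §3.5] gives the three statements. ∎

## 9. Proof of Theorem C

Let $V$ now be the generic fibre of $\mathcal W_n$. By [E3, Theorem D(iii)], the monodromy on the symmetric locus lies in $\mathrm{Sp}(V)$. We prove equality on the ray through $a=(s_1^2,-s_1^2,s_2^2,-s_2^2,\dots)$, where the products $s_is_j$ with $i\le j$ are linearly independent over $\mathbb F_{p^2}$. We use three facts.

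- By [E3, §2], after inverting the coordinate, the restriction to the ray is the Fourier transform of the middle extension of $\bigotimes_i[\times a_i]^*\mathcal K\ell_2$. It is irreducible, because the $a_i$ are distinct [FKM].
- By the same description, the monodromy at $0$ is unipotent. Its blocks are those of the $n$-th tensor power of a block of size two, each shortened by one. So there is a unique largest block.
- By [E3, Theorem A], wild inertia $P_\infty$ acts through an elementary abelian group. Its nontrivial characters each occur once. They correspond additively to the quadratic forms $L^2$, where $L=\sum\zeta_is_i$ with $\zeta_i\in\mu_4$.

*A Sidon property.* Suppose $Q_1+Q_2=Q_3+Q_4\ne0$, where each $Q_j$ is such a form or $0$. We claim that $\{Q_1,Q_2\}=\{Q_3,Q_4\}$.

Compare coefficients of $s_1^2$, using $p\ge5$. This settles the case where some $Q_j=0$. Otherwise, after renumbering, we can write $Q_j=L_j^2$ with $L_1-L_3$ and $L_4-L_2$ free of $s_1$. Then
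$$(L_1-L_3)(L_1+L_3)=(L_4-L_2)(L_4+L_2).$$
If both sides vanish, we are done. Otherwise unique factorization gives $L_4+L_2=\zeta(L_1+L_3)$ and $L_4-L_2=\zeta^{-1}(L_1-L_3)$ with $\zeta\in\mu_4$. For $\zeta=\pm1$ we get $Q_4=Q_1$. For $\zeta=\pm i$ we get $Q_3+Q_4=0$, which was excluded.

*The identity component is irreducible.* If $P_\infty$ moved one of its isotypic components, the characters of $P_\infty$ would contain an affine $\mathbb F_p$-line, contrary to the Sidon property. Inertia at $0$ is unipotent, so it also fixes each component. These two groups normally generate $\pi_1(\mathbb G_m)$, so there is only one component. The unique largest Jordan block shows that its multiplicity is one.

*Conclusion.* Since $P_\infty$ is not scalar, it acts nontrivially on the Lie algebra $\mathfrak h\subset\mathfrak{sp}(V)=\operatorname{Sym}^2V$. By the Sidon property, an eigenvector with nontrivial character is a product of two orthogonal vectors. As an endomorphism it has square zero and rank at most two. So $V$ has Dynkin index at most two under some simple factor of $\mathfrak h$.

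By Dynkin's tables [Dy], index one occurs only for the standard representations of $\mathfrak{sl}$ and $\mathfrak{sp}$. Index two occurs for these tensored with a two-dimensional representation, for the standard representations of $\mathfrak{so}$, for $G_2$ in dimension $7$, and for $\mathfrak{spin}_7$ in dimension $8$. Among these, only the standard representation of $\mathfrak{sp}$ is symplectic. Hence $\mathfrak h=\mathfrak{sp}(V)$. ∎
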